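\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The minimum that forces a sum of squares]{On the minimum that forces an integral quadratic form to be a sum of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 11E12, 11E25; Secondary 11H06}
\keywords{Sums of squares, Waring's problem, Representations of cosets}

\begin{abstract}
Let $\mu_\z(n)$ be the least positive integer such that every positive definite integral quadratic form in $n$ variables with minimum at least $\mu_\z(n)$ is a sum of squares of integral linear forms. The known upper bound for this number is exponential in $\sqrt n$. We prove that
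\[ n^2\log n\ll \mu_\z(n)\ll n^2(\log n)^{11}, \]
and that $O(n(\log n)^3)$ squares suffice above the upper bound. The same estimates hold for sums of odd squares.
\end{abstract}

\maketitle

\section{Introduction}

Lagrange's four-square theorem extends to quadratic forms in a few variables. Mordell \cite{M1} and Ko \cite{Ko} showed that for $n\le5$ every positive definite form with an integral $n\times n$ Gram matrix is a sum of $n+3$ squares of integral linear forms. In six variables this breaks down, since $E_6$ is not a sum of squares at all \cite{M2}. There is no local obstruction, so the theorem of Hsia, Kitaoka and Kneser \cite{HKK} implies that the exceptional forms in $n$ variables have bounded minimum. This paper determines how large that minimum can be, up to a power of $\log n$.

The question underlies the work on the quadratic Waring's problem. That problem asks for the least number $g_\z(n)$ of squares that suffices for all sums of squares in $n$ variables. Icaza \cite{I} bounded $g_\z(n)$ by making the constant in \cite{HKK} effective, and Kim and Oh \cite{KO} obtained a bound exponential in $n$. Beli, Chan, Icaza and Liu \cite{BCIL} proved that a minimum of size $e^{O(\sqrt n)}$ forces a representation by $O(n^2)$ squares, and deduced that $g_\z(n)\le e^{O(\sqrt n)}$. Their method was extended to number fields in \cite{CI}, and by D.~Kim \cite{K} to sums of odd squares, where the corresponding invariant is called $g_\Delta(n)$.

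Let $K$ be a positive definite $\z$-lattice with quadratic map $Q$ and bilinear form $B$, and suppose that it is \emph{integral}, that is, $B(K,K)\subseteq\z$. We write $\mu(K)$ for its minimum and $dK$ for its discriminant. Let $I_r$ be the standard lattice $\z^r$ and let $\Sigma_r=I_r+\frac12(1,\dots,1)$. By \cite[Section 3]{K}, the study of sums of odd squares reduces to representing cosets $K+\frac12w$ by $\Sigma_r$, where $w\in K$ is primitive. For such a representation to exist, $w$ must be \emph{characteristic}: $Q(x)\equiv B(w,x)\pmod 2$ for all $x\in K$.

Let $\mu_\z(n)$ be the least positive integer such that every integral lattice $K$ of rank $n$ with $\mu(K)\ge\mu_\z(n)$ is represented by some $I_r$. Define $\mu_\Delta(n)$ in the same way for representations by $\Sigma_r$ of the cosets $K+\frac12w$ with $w$ primitive and characteristic. Our main result is the following.

\begin{thm}\label{thm1}
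There are absolute constants $c,C>0$ such that, for every $n\ge2$, both $\mu_\z(n)$ and $\mu_\Delta(n)$ lie between
\[ c\,n^2\log n\qquad\text{and}\qquad C\,n^2(\log n)^{11}. \]
\end{thm}

The upper bound comes from a finer statement. Put
\[ \delta(K)=\min\{(dK')^{1/\rk K'} : K'\text{ is a nonzero sublattice of }K\}. \]
Minkowski's theorem gives $\delta(K)\ge\mu(K)/\rk K$.

\begin{thm}\label{thm2}
There is an absolute constant $C$ with the following property. Let $n\ge2$, and let $K$ be an integral lattice of rank at most $n$ with $\delta(K)\ge Cn(\log n)^{11}$.
\begin{enumerate}
\item $K$ is represented by $I_r$ for some $r\le Cn(\log n)^3$.
\item If $w\in K$ is primitive and characteristic, then $K+\frac12w$ is represented by $\Sigma_r$ for some $r\le Cn(\log n)^3$.
\end{enumerate}
\end{thm}

Both the hypothesis and the number of squares are optimal apart from the logarithms. As a by-product, the bounds in \cite{BCIL} and \cite{K} become polynomial.

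\begin{cor}\label{cor}
Both $g_\z(n)$ and $g_\Delta(n)$ are $O(n^2(\log n)^{11})$.
\end{cor}

As in \cite{BCIL}, we start by rounding a real square root of the form. There the rounding error is absorbed entry by entry in a reduced basis, and the skewness of that basis causes the exponential loss. Here we write the error as a \emph{difference} of two small sums of squares, with the help of the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}. We then split the form into $O(\log n)$ pieces placed around a cycle. A combinatorial lemma lets each piece supply the squares that were subtracted in the piece before it.

The use of the relation lattice of Gaussian vectors is modelled on the leftover hash lemma of \cite{AGHS}. We need its tensor product with a second lattice, which is related to Bost's conjecture (see \cite{CY}), but no result on that conjecture is used. The lower bound is a counting argument. The weaker bound $\mu_\z(n)\gg n^2$ is implicit in the work of Conway and Sloane \cite{CS}.

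Section \ref{gauss} collects facts on Gaussian sums. Section \ref{geom} restates the problem in terms of matrices and reduces odd squares to ordinary squares. Section \ref{lemmas} contains the main lemmas. The upper bounds are proved in Section \ref{upper} and the lower bounds in Section \ref{lower}.

Our terminology for $\z$-lattices follows \cite{OM}. All implied constants are absolute. It is enough to prove the results for large $n$, so \emph{we assume throughout that $n$ is sufficiently large}, and we put $\ell=100\log n$.

\section{Gaussian sums over lattices}\label{gauss}

Let $M$ be a lattice in a Euclidean space. We denote its dual in $\R M$ by $M^*$, its covolume in $\R M$ by $\vol M$, and the lengths of its successive minima by $\lambda_i(M)$. The zero lattice has covolume $1$. For a primitive sublattice $N$, we identify $M/N$ with the projection of $M$ to $N^\perp$. The primitive sublattices of $M^*$ are the duals of these quotients. We say that $M$ is \emph{$a$-sparse} if $\vol N\ge a^{\rk N}$ for every sublattice $N$. An orthogonal sum of $a$-sparse lattices is $a$-sparse.

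If $M$ has rank $k$, a ball of radius $R$ contains at most $(1+2R/\lambda_1(M))^k$ points of $M$. We also use Minkowski's inequality $\prod_i\lambda_i(M)\le k^{k/2}\vol M$ and the transference inequality $\lambda_k(M)\lambda_1(M^*)\le k$ of \cite{Ba}.

For a matrix $X$, we write $|X|$ for the Euclidean norm of its entries and $\|X\|$ for its operator norm. The notation $X\preceq Y$ means that $Y-X$ is positive semidefinite.

Put $\rho_s(x)=e^{-\pi|x|^2/s^2}$, $\rho_s(S)=\sum_{x\in S}\rho_s(x)$ and $\rho=\rho_1$. For $x\in\R M$, Poisson summation reads
\begin{equation}\label{poisson}
\rho(M+x)=\frac1{\vol M}\sum_{y\in M^*}\rho(y)e^{2\pi i\langle x,y\rangle}.
\end{equation}
Hence $\rho_s(M+x)\le\rho_s(M)$. It also follows, for $s\ge1$ and $N$ primitive, that
\begin{equation}\label{rho}
\rho(M)=\frac{\rho(M^*)}{\vol M},\qquad \rho_s(M)\le s^{\rk M}\rho(M),\qquad \rho(M)\le\rho(N)\rho(M/N).
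\end{equation}

The reverse Minkowski theorem \cite[Theorem 1.2]{RS} states that a $1$-sparse lattice $M$ of rank $k\ge1$ satisfies $\rho_{1/t}(M)\le\frac32$, where $t=10(\log k+2)$.

\begin{lem}\label{rm}
Let $\rk M\le2n$. If $M$ is $s\ell$-sparse with $s\ge1$, then $\rho(M)\le1+2^{-9s^2}$. If $M$ is $1$-sparse, then $\rho(M)\le(1+2^{-9})\ell^{\rk M}$.
\end{lem}
\begin{proof}
Since $t\le\ell/3$, in the first case $\rho_{3s}(M\setminus\{0\})\le\frac12$. Raise this inequality to the power $9s^2$. The second assertion follows from the first, applied to $\ell M$, and \eqref{rho}.
\end{proof}

\begin{lem}\label{round}
Suppose that $\rho(M^*)\le\frac32$ and $x\in\R M$. Choose $X\in M+x$ with probability proportional to $\rho(X)$. Then
\[ \Pr(|\langle X,y\rangle|\ge t)\le6e^{-\pi t^2} \]
for every unit vector $y$ and $t\ge0$. If $M$ consists of $p\times q$ matrices, then $M+x$ contains a matrix of operator norm $O(\sqrt{p+q})$.
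\end{lem}
\begin{proof}
For $y\in\R M$, \eqref{poisson} gives
\[ \E\, e^{2\pi\langle X,y\rangle}=e^{\pi|y|^2}\,\frac{\rho(M+x-y)}{\rho(M+x)}\le3e^{\pi|y|^2}. \]
By projection the upper bound holds for all $y$, and Markov's inequality gives the tail estimate. Next, $\|X\|\le2\max|\langle X,ab^\top\rangle|$, where $a$ and $b$ run over $\frac14$-nets of the two unit spheres. There are at most $9^{p+q}$ such pairs, so a union bound finishes the proof.
\end{proof}

\section{Geometric formulation of the problem}\label{geom}

Let $L$ be a lattice of full rank in $\R^k$ and let $\Lambda=L^*$. The matrices that map $L$ into $\Lambda$ are the integral combinations of the $zz'^\top$ with $z,z'\in\Lambda$. Let $S(\Lambda)$ be the group of symmetric matrices among them. The integral quadratic forms on $L$ are the functions $x^\top Xx$ with $X\in S(\Lambda)$. By a \emph{square} we mean a matrix $zz^\top$ with $z\in\Lambda$, possibly zero.

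A representation of the form $X$ by $I_r$ is the same as an expression $X=\sum_{a=1}^rz_az_a^\top$. It sends $L+\frac12w$ into $\Sigma_r$ exactly when every $\langle w,z_a\rangle$ is odd.

\begin{lem}\label{mod2}
Every $X\in S(\Lambda)$ is congruent modulo $2S(\Lambda)$ to a sum of $2k$ squares.
\end{lem}
\begin{proof}
A symmetric bilinear form over $\mathbb F_2$ is an orthogonal sum of lines and hyperbolic planes. The Gram matrix of a hyperbolic plane is the sum of the squares of $(1,0)$, $(0,1)$ and $(1,1)$.
\end{proof}

\begin{prop}\label{odd}
Part {\rm(1)} of Theorem \ref{thm2} implies part {\rm(2)}, with a larger constant.
\end{prop}
\begin{proof}
Let (1) hold with the constant $C\ge1$. Put $r=\lfloor Cn(\log n)^3\rfloor$, and assume that $\delta(K)\ge16Cn(\log n)^{11}$. Let $D=\delta(K)/\ell^4$, and realize $K$ as a lattice $L\subset\R^k$ with the form $DI$. Then $L$ is $\ell^2$-sparse. Call $z\in\Lambda$ odd or even according to the parity of $\langle w,z\rangle$. The even vectors form a lattice $\Lambda_0$ with dual $L_0=L+\z\frac w2$.

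Take a basis of $L$ that starts with $w$, and use the dual basis in $\Lambda$. A form with Gram matrix $(m_{ij})$ lies in $2S(\Lambda_0)$ exactly when
\begin{equation}\label{cong}
8\mid m_{11},\qquad4\mid m_{1j},\qquad2\mid m_{ij}\qquad(i,j\ge2).
\end{equation}
Start from the Gram matrix of $K$. By Lemma \ref{mod2}, we obtain the last condition after subtracting at most $2n$ squares of vectors with first coordinate $1$. These subtractions preserve the congruences $m_{1j}\equiv m_{jj}\pmod2$, so $m_{1j}$ is now even for $j\ge2$. Subtract the square of $(1,m_{12},\dots,m_{1k})$, and then at most seven copies of the square of $(1,0,\dots,0)$, to reach \eqref{cong}.

We have found $O(n)$ odd vectors $z_a$ with $DI-\sum z_az_a^\top\in2S(\Lambda_0)$. This property depends only on their classes modulo $4\Lambda$. Take $r$ further odd vectors $v_a$. By Lemma \ref{rm} we have $\rho(\frac14L)^{n^2}\le\frac32$, so Lemma \ref{round} applies to matrices with $O(r)$ rows in $4\Lambda$. We may therefore change all these vectors modulo $4\Lambda$ so that
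\[ Y=\sum z_az_a^\top+2\sum v_av_a^\top \]
has operator norm $O(r)$. For large $n$ this is at most $D/2$.

The form $X=\frac12(DI-Y)$ is integral on $L_0$. Since $X\succeq\frac D4I$ and $2L_0\subseteq L$, its invariant $\delta$ is at least $\delta(K)/16$. By (1), $X=\sum_{a=1}^ry_ay_a^\top$ with $y_a\in\Lambda_0$. Thus $DI$ is the sum of the squares of the odd vectors $z_a$, $v_a+y_a$ and $v_a-y_a$.
\end{proof}

\section{Lemmas}\label{lemmas}

In this section $A=\ell^4$, and $L\subset\R^n$ is an $A$-sparse lattice of rank $n$ whose dual $\Lambda$ satisfies $\lambda_1(\Lambda)\ge n^{-12}$. Lemma \ref{rm} and transference give
\begin{equation}\label{standing}
\rho_\ell(L)\le1+n^{-10},\qquad\lambda_n(L)\le n^{13},\qquad\vol L\le n^{13n}.
\end{equation}
Let $\Gamma$ be the lattice of real $n\times n$ matrices that map $\Lambda$ into $L$. For any real $n\times n$ matrix $\theta$, put
\[ \phi(\theta)=\frac1{\rho(\Lambda)}\sum_{v\in\Lambda}\rho(v)\,\rho(L-\theta v). \]
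This function is $\Gamma$-periodic and at most $\rho(L)$. We first show that it is rarely large.

\begin{lem}\label{inverse}
{\rm(1)} If $\phi(\theta)\ge0.9$, then $|\theta-\gamma|\le1$ for some $\gamma\in\Gamma$.

\noindent{\rm(2)} For $r\ge1$, the set where $\phi\ge e^{-r}$ is covered modulo $\Gamma$ by $\exp(O(rn\log n))$ Euclidean balls of radius $6\sqrt r$.
\end{lem}

\begin{proof}
Consider the lattice
\[ \mathcal L=\{(v,x-\theta v):v\in\Lambda,\ x\in L\}\subset\R^{2n}. \]
By \eqref{rho}, $\phi(\theta)=\rho(\mathcal L)/\rho(\Lambda)\le\rho(\mathcal L)\vol\Lambda$.

Let $M$ be a primitive sublattice of $\mathcal L$. Let $\Lambda'\subseteq\Lambda$ be its projection to the first factor, and let $\iota$ be the index of $\Lambda'$ in $\bar\Lambda=\Lambda\cap\R\Lambda'$. Define the primitive sublattices
\[ L'=\{x\in L:(0,x)\in M\},\qquad L''=L\cap\Lambda'^\perp \]
of $L$. The quotient of $M$ by $0\oplus L'$ is the graph of a linear map $-\xi$ on $\Lambda'$, which we extend by zero on $\Lambda'^\perp$. Then
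\begin{equation}\label{xi}
(\theta-\xi)\Lambda'\subseteq L+\R L'.
\end{equation}
Since $\vol\bar\Lambda=\vol\Lambda\cdot\vol L''$, we have
\begin{equation}\label{height}
H(M):=\frac{\vol M}{\vol\Lambda}=\iota\cdot\vol L'\cdot\vol L''\cdot\det(I+\xi^\top\xi)^{1/2}.
\end{equation}
As $\rk M=n+\rk L'-\rk L''$, it follows that $H(M)\ge A^{|\rk M-n|}$.

Choose a sublattice $M_0$ of $\mathcal L$ with least covolume. Choose $M_1\subseteq M_0$ to minimize $\ell^{\rk M_1}\vol M_1$, and $M_2\supseteq M_0$ to minimize $\ell^{-\rk M_2}\vol M_2$. All three are primitive. By minimality, $M_1^*$ and $\mathcal L/M_2$ are $\ell$-sparse, while $(M_0/M_1)^*$ and $M_2/M_0$ are $1$-sparse. Put $H=H(M_0)$ and $j=\rk M_2-\rk M_1$. Applying \eqref{rho} and Lemma \ref{rm} to these four lattices gives
\[ \phi(\theta)\le(1+2^{-9})^4\ell^j/H\le1.01\,\ell^j/H. \]
Minimality also gives $A^j\le H(M_1)H(M_2)\le\ell^jH^2$. Hence $\ell^j\le H^{2/3}$, and
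\[ H\le(1.01/\phi(\theta))^3. \]
From now on $\Lambda',L',L'',\iota,\xi$ are the data attached to $M_0$.

(1) Here $H^2<2$. By \eqref{height}, $L'=L''=0$, $\iota=1$ and $|\xi|^2\le H^2-1<1$. By \eqref{xi}, $\theta-\xi\in\Gamma$.

(2) Here $H\le e^{4r}$. We describe $\theta$ in three steps, with $\exp(O(rn\log n))$ possibilities at each step.

First we specify $L'$, $L''$ and $\Lambda'$. Let $x_1,\dots,x_k$ be vectors attaining the successive minima of $L'$ and then those of $L''$. By \eqref{height} and Minkowski's inequality, $k\le4r$ and $\prod|x_i|\le n^{2r}e^{4r}$. So the positive integers $a_i=\lceil\log|x_i|\rceil$ have sum $O(r\log n)$, and there are $\exp(O(r\log n))$ such sequences. Given $a_i$, there are at most $(3e^{a_i})^n$ choices of $x_i$. These vectors, together with $\rk L'$, determine $L'$, $L''$ and $\bar\Lambda$. Finally, $\iota\le e^{4r}$, and $\bar\Lambda$ has at most $\iota^n$ sublattices of index $\iota$.

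Next we specify $\theta-\xi$ modulo $\Gamma$ to within distance $1$. Let $W$ be the space of matrices that map $\Lambda'$ into $\R L'$. By \eqref{xi}, $\theta-\xi$ induces a homomorphism $\Lambda'\to L/L'$, which determines it modulo $W$. The homomorphisms that extend to $\bar\Lambda$ come from $\Gamma$. Hence $\theta-\xi$ lies in one of at most $\iota^n$ cosets of $\Gamma+W$. Fix independent vectors $f_1,\dots,f_n\in L$ of length at most $n^{13}$. The space $W$ is spanned by at most $2n^2$ elements of $\Gamma$, namely $x_if_m^\top$ for the $x_i$ chosen in $L'$ and $f_mx_i^\top$ for those chosen in $L''$. Modulo $\Gamma$, their coefficients lie in $[0,1)$. Rounding these down to multiples of $(2n^{15}|x_i|)^{-1}$ causes a total error of at most $1$, and leaves at most $\prod_i(3n^{15}|x_i|)^n$ possibilities.

Finally, the singular values $s_i$ of $\xi$ satisfy $\prod(1+s_i^2)\le e^{8r}$, so $\sum\min(1,s_i^2)\le12r$. Up to an error of norm $\sqrt{12r}$, the matrix $\xi$ is therefore a sum of at most $12r$ terms $p_iq_i^\top$ with $|p_i|=|q_i|=\sqrt{s_i}>1$. The positive integers $b_i=\lceil\log s_i\rceil$ have sum $O(r)$. Given $b_i$, approximate $p_i$ and $q_i$ from a $(3ne^{b_i})^{-1}$-net of the ball of radius $e^{b_i}$, with at most $(7ne^{2b_i})^n$ points. This adds an error of at most $1$. The total error is at most $\sqrt{12r}+2\le6\sqrt r$.
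\end{proof}

\begin{lem}\label{kernel}
There are an integer $g$, depending only on $n$, with $n(\log n)^2\le g=O(n(\log n)^2)$, and a $g\times n$ matrix $V$ whose rows generate $\Lambda$, such that
\[ \tfrac g{20}I\preceq V^\top V\preceq gI\qquad\text{and}\qquad\rho_{1/\sqrt2}(N^*\otimes L)\le\tfrac32, \]
where $N=\{t\in\z^g:V^\top t=0\}$.
\end{lem}

\begin{proof}
Choose an absolute constant $C_0\ge4$ so that, with $T=C_0n\log n$, the number of balls in Lemma \ref{inverse}(2) is at most $e^{Tr/2}$. Put $h=\lceil200T\log n\rceil$ and $g=2h$. Choose the rows $v_1,\dots,v_g\in\Lambda$ independently, with probability proportional to $\rho$, and put $G_s=\sum_{a\le s}v_av_a^\top$. For $h\le s\le g$, let $\mathcal G_s$ be the event that
\[ G_h\succeq\tfrac g{20}I,\qquad G_s\preceq gI,\qquad\sum_{a\in S}v_av_a^\top\preceq\tfrac g{40}I \]
for all $S\subseteq\{1,\dots,s\}$ with at most $n$ elements.

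The $v_a$ are subgaussian by Lemma \ref{round}. Poisson summation gives
\[ \E\,v_av_a^\top=\frac1{2\pi}I-\frac1{\rho(L)}\sum_{x\in L}\rho(x)xx^\top, \]
and the last term has norm $o(1)$ by \eqref{standing}. For a fixed set of $m$ indices, \cite[Remark 5.40]{V} gives
\[ \Big\|\frac1m\sum v_av_a^\top-\E\,v_1v_1^\top\Big\|\le\max(\varepsilon,\varepsilon^2),\qquad\varepsilon=\frac{O(\sqrt n)+t}{\sqrt m}, \]
with probability at least $1-2e^{-ct^2}$, where $c>0$ is absolute. Take $t=\sqrt n$ for $G_h$ and $G_g$. For each of the at most $g^n$ sets of size $n$, take $t^2$ to be a large multiple of $n\log n$. This shows that $\Pr(\mathcal G_g)=1-o(1)$.

Assume that $\mathcal G_s$ holds. For $x=(x_1,\dots,x_s)\in L^s$, let $E(x)$ be the minimum of $\sum_a|x_a-\theta v_a|^2$ over real matrices $\theta$, and let $\theta_x$ be the minimizer. Thus
\begin{equation}\label{pyth}
\sum_a|x_a-\theta v_a|^2=E(x)+|(\theta-\theta_x)G_s^{1/2}|^2.
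\end{equation}
An element $\gamma\in\Gamma$ acts on $L^s$ by adding $(\gamma v_a)_a$. This action is free, preserves $E$, and adds $\gamma$ to $\theta_x$. Give the class of $x$ the weight $e^{-2\pi E(x)}$, and let $\Phi_s\ge1$ be the total weight of $L^s/\Gamma$. We will show that $\Phi_s$ decreases to nearly $1$.

By \eqref{pyth} and \eqref{standing},
\begin{equation}\label{start}
\begin{aligned}
\Phi_s&=\det(2G_s)^{n/2}\int_{\R^{n\times n}/\Gamma}\prod_{a\le s}\rho_{1/\sqrt2}(L-\theta v_a)\,d\theta\\
&\le(2g)^{n^2/2}(\vol L)^{2n}\rho(L)^g\le e^{n^3}.
\end{aligned}
\end{equation}
Let $\Omega(\tau)$ be the total weight of the classes with $\phi(\theta_x)\ge\tau$. We claim that
\begin{equation}\label{mass}
\Omega(e^{-r})\le e^{Tr}\quad(r\ge1),\qquad\Omega(0.9)\le1+n^{-5}.
\end{equation}
If $|\theta_x-\theta_0|\le6\sqrt r$, then \eqref{pyth} gives
\[ e^{-2\pi E(x)}\le e^{-\pi E(x)/\ell^2}\le e^{36\pi gr/\ell^2}\prod_a\rho_\ell(x_a-\theta_0v_a). \]
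The sum over all such $x$ is at most $e^{36\pi gr/\ell^2}\rho_\ell(L)^g\le e^{Tr/2}$, since $g/\ell^2=O(n)$. With Lemma \ref{inverse}(2), this proves the first bound.

By Lemma \ref{inverse}(1), each class counted in $\Omega(0.9)$ has a representative with $|\theta_x|\le1$. For this representative,
\[ |x|^2-E(x)=|\theta_xG_s^{1/2}|^2=\Big|\sum_ax_av_a^\top G_s^{-1/2}\Big|^2. \]
If $|x|^2\ge2g$, the middle expression is at most $g\le|x|^2/2$. Otherwise at most $2g/A^2\le n$ of the $x_a$ are nonzero, and the last expression is at most $\frac g{40}\cdot\frac{20}g|x|^2$. In both cases $E(x)\ge|x|^2/2$. Hence $\Omega(0.9)\le\rho(L)^s$, and \eqref{mass} follows.

Now add the vector $v=v_{s+1}$. Minimizing over $\theta$ by means of \eqref{pyth} gives
\[ E(x,x')=E(x)+\frac{|x'-\theta_xv|^2}{1+v^\top G_s^{-1}v}\qquad(x'\in L). \]
On $\mathcal G_{s+1}$ the denominator is at most $2$, so
\[ \Phi_{s+1}\le\Psi:=\sum_{x\in L^s/\Gamma}e^{-2\pi E(x)}\rho(L-\theta_xv). \]
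For every $v$ we have $\Psi\ge1$. The expectation of $\Psi$ over $v$ is $F=\sum e^{-2\pi E(x)}\phi(\theta_x)$.

Write $y=\log\Phi_s$. If $y\ge4T$, apply \eqref{mass} with $r=y/(2T)\ge2$. This gives $F\le e^{y-r}+2e^{y/2}\le2e^{y-r}$, so $\log F\le y-y/(4T)$. If $y<4T$, the second bound in \eqref{mass} gives $F\le0.9e^y+0.1+n^{-4}$, so
\[ \log F\le y-\frac{1-e^{-y}}{10}+n^{-4}\le y-\frac y{10(1+y)}+n^{-4}. \]
In both cases $\log F\le(1-\frac1{50T})y+n^{-4}$. Let $e_s$ be the expectation of the variable that equals $\log\Phi_s$ on $\mathcal G_s$ and $0$ elsewhere. Since $\mathcal G_{s+1}\subseteq\mathcal G_s$ and $\log\Psi\ge0$, Jensen's inequality gives
\[ e_{s+1}\le\Big(1-\frac1{50T}\Big)e_s+n^{-4}. \]
By \eqref{start} and the choice of $h$, we obtain $e_g\le n^{-1}+hn^{-4}=o(1)$. Some outcome therefore satisfies both $\mathcal G_g$ and $\Phi_g\le\frac32$.

Fix this outcome. If the $v_a$ generated a proper sublattice of $\Lambda$, some $\theta\notin\Gamma$ would map all of them into $L$. This would give a second class of weight $1$, which is impossible. Finally, $E(x)$ is the squared length of the projection of $x\in\z^g\otimes L$ to $\R N\otimes\R^n$. The image of this projection is $N^*\otimes L$, so $\rho_{1/\sqrt2}(N^*\otimes L)\le\Phi_g$.
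\end{proof}

Fix $g$, $V$ and $N$ as in Lemma \ref{kernel}.

\begin{lem}\label{difference}
There is an absolute positive integer $\kappa$ with the following property. Let $\mathcal P$ be the set of sums of $2g$ squares that have operator norm at most $\kappa g$. For every $X\in S(\Lambda)$ with $0\preceq X\preceq(g^2/n)I$, there is $P\in\mathcal P$ such that $X+P$ is a sum of $2g$ squares.
\end{lem}
\begin{proof}
By Lemma \ref{mod2}, there is a $2n\times n$ matrix $Z$ with rows in $\Lambda$ such that $X-Z^\top Z=2R$ with $R\in S(\Lambda)$. We are free to change the rows modulo $2\Lambda$. Since $\rho_2(L)^{2n}\le\frac32$, Lemma \ref{round} lets us assume that $\|Z-Z_0\|=O(\sqrt n)$, where $Z_0$ is $X^{1/2}$ with $n$ zero rows appended. Then
\[ \|R\|=O\big(\sqrt{n\|X\|}+n\big)=O(g). \]

The rows of $V$ generate $\Lambda$, so the equation $V^\top Y=R$ has a solution with rows in $\Lambda$. These solutions form a coset of $N\otimes\Lambda$. The real solution $V(V^\top V)^{-1}R$ has operator norm $O(\sqrt g)$. By Lemma \ref{kernel}, we may apply Lemma \ref{round} to $\frac1{\sqrt2}N\otimes\Lambda$. It gives a solution $Y$ with rows in $\Lambda$ and $\|Y\|=O(\sqrt g)$. Since $R$ is symmetric,
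\[ X+(V^\top V+Y^\top Y)=Z^\top Z+(V+Y)^\top(V+Y). \]
We take $P=V^\top V+Y^\top Y$.
\end{proof}

The last lemma will remove the term $P$. Its proof adapts the classical halving argument for dominating sets in tournaments \cite{Er}. A construction based on a theorem of Haight shows that $j$ cannot be replaced by a constant; see \cite{AHL}.

\begin{lem}\label{cycle}
Let $\mathcal S$ be a nonempty finite set, and let $j\ge1$ satisfy $2^j>2\log_2|\mathcal S|$. Let $\to_1,\dots,\to_{2j}$ be relations on $\mathcal S$. Suppose that for every $i$ and all $a,a'\in\mathcal S$ there is $b$ with $a\to_ib$ and $a'\to_ib$. Then there is a closed walk
\[ a_0\to_1a_1\to_2\cdots\to_{2j}a_{2j}=a_0. \]
\end{lem}
\begin{proof}
Let $\Rightarrow$ be the composite of the first $j$ relations and $\Rightarrow'$ the composite of the others. By merging in pairs, any list of at most $2^j$ elements has a common successor under $\Rightarrow$, and also one under $\Rightarrow'$. Suppose that no pair satisfies both $a\Rightarrow b$ and $b\Rightarrow'a$.

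We build two lists, both initially empty. Let $U$ be the set of common $\Rightarrow$-successors of the first list, and $U'$ the set of common $\Rightarrow'$-successors of the second. One of the conditions $a\Rightarrow b$ and $b\Rightarrow'a$ fails for at least half of the pairs $(a,b)\in U'\times U$. In the first case, appending a suitable $a$ to the first list removes at least half of $U$. In the second, appending a suitable $b$ to the second list removes at least half of $U'$. After $2^j$ steps we have $|U||U'|\le|\mathcal S|^22^{-2^j}<1$. But both sets are still nonempty, which is a contradiction.
\end{proof}

\section{Upper bounds for $\mu_\z(n)$ and $\mu_\Delta(n)$}\label{upper}

In this section an integral lattice $K$ is regarded as a Euclidean lattice with $Q(x)=|x|^2$. A \emph{frame} for $K$ is a sequence $z_1,\dots,z_m\in K^*$ such that $\sum z_az_a^\top$ is the identity on $\R K$. It is the same as a representation of $K$ by $I_m$. We say that the frame has \emph{cost} $R$ if every $z\in K^*$ can be written as $\sum t_az_a$ with $t\in\z^m$ and $|t|\le R(1+|z|)$.

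We first treat lattices whose duals have no very short vectors.

\begin{prop}\label{main}
There is an integer $\delta_0=O(n(\log n)^{11})$ with the following property. Let $K$ be an integral lattice of rank less than $n$ with $\delta(K)\ge\delta_0$ and $\lambda_1(K^*)\ge n^{-12}$. Then $K$ has a frame of cost $n$ with $O(n(\log n)^3)$ vectors.
\end{prop}
\begin{proof}
Put $j=\lceil4\log_2n\rceil$, $\delta_0=\lceil100\kappa jgA^2\rceil$ and $D=\delta_0/A^2$. Enlarge $K$ to a lattice $\tilde K=K\perp\langle\delta_0,\dots,\delta_0\rangle$ of rank $n$. Then $L=D^{-1/2}\tilde K$ satisfies the assumptions of Section \ref{lemmas} and contains a vector $x_0$ of length $A$. The form of $\tilde K$ becomes $DI\in S(\Lambda)$.

Let $G=V^\top V$. Put $X_i=40\kappa G$ for $i<2j$, and define $X_{2j}$ by
\[ X_1+\dots+X_{2j}=DI-G. \]
Then $2\kappa gI\preceq X_i\preceq DI\preceq(g^2/n)I$ for every $i$. For $P,P'\in\mathcal P$, write $P\to_iP'$ if $X_i-P+P'$ is a sum of $4g$ squares.

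Given $P_1,P_2\in\mathcal P$, Lemma \ref{difference} provides $P'\in\mathcal P$ such that $X_i-P_1-P_2+P'$ is a sum of $2g$ squares. Adding $P_2$ shows that $P_1\to_iP'$, and adding $P_1$ shows that $P_2\to_iP'$. Moreover,
\[ |\mathcal P|\le(1+2n^{12}\sqrt{\kappa g})^{2gn}\le2^{n^3}. \]
So Lemma \ref{cycle} gives a closed walk $P_0,\dots,P_{2j}=P_0$, and
\[ DI=G+\sum_{i=1}^{2j}(X_i-P_{i-1}+P_i). \]
This is a sum of $(8j+1)g$ squares, among them the squares of the rows of $V$.

It remains to bound the cost. Since $N^*\otimes x_0\subseteq N^*\otimes L$, we have $\rho(\sqrt2AN^*)\le\frac32$. For $z\in\Lambda$, the equation $V^\top t=z$ has an integral solution, and it has a real solution of length $O(|z|/\sqrt g)$. By Lemma \ref{round}, it has an integral solution with
\[ |t|=O\big(|z|/\sqrt g+A\sqrt g\big)\le n\big(1+|z|/\sqrt D\big). \]
After rescaling, we obtain a frame of cost $n$ for $\tilde K$. Its projection to $\R K$ is the required frame.
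\end{proof}

Very short dual vectors can be handled one at a time.

\begin{prop}\label{extend}
Let $K$ be an integral lattice, and let $b\in K^*$ be a primitive vector of length $\varepsilon$. Suppose that $K_1=K\cap b^\perp$ has a frame of cost $R\ge1$ with $m\ge1$ vectors, and that $6R^2\sqrt m\,\varepsilon\le1$. Let $\beta\ge2$ be an integer and let $k=\lceil\log_\beta(1/\varepsilon)\rceil$. Then $K$ has a frame of cost $R+k\beta+4$ with at most $m+k+5$ vectors.
\end{prop}
\begin{proof}
We have $K_1^*=K^*/\z b$. Lift the given frame $(z_a)$ to vectors $\tilde z_a=z_a+\tau_ab\in K^*$ with $|\tau_a|\le\frac12$, and put $y=\sum\tau_az_a$. The matrix
\[ I-\sum\tilde z_a\tilde z_a^\top=(\varepsilon^{-2}-|\tau|^2)bb^\top-yb^\top-by^\top \]
maps $K$ into $K^*$. Apply it to a vector $x\in K$ with $\langle x,b\rangle=1$ and project to $b^\perp$. This shows that $y\in K_1^*$.

Since $|y|\le|\tau|\le\sqrt m/2$, we can write $y=\sum t_az_a$ with $t\in\z^m$ and $|t|\le R(1+\sqrt m/2)$. Replace $\tau$ by $\tau-t$. Now $y=0$ and $|\tau|\le2R\sqrt m$. The displayed matrix is then $\nu bb^\top$, where $\nu$ is an integer and $\nu\ge\frac89\varepsilon^{-2}$.

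Put $q=\lfloor1/(2\varepsilon)\rfloor\ge1/(3\varepsilon)$. Adjoin the vector $qb$, and the vectors $\beta^ib$ with $1\le\beta^i\le q$, of which there are at most $k$. The squares of their coefficients add up to at most $\frac73q^2\le\nu$. By Lagrange's theorem, four more multiples of $b$ complete the frame.

Let $z\in K^*$, and write its projection as $\sum t_az_a$ with $t\in\z^m$ and $|t|\le R(1+|z|)$. Then $z-\sum t_a\tilde z_a=\sigma b$ for an integer $\sigma$, and
\[ |\sigma|\le|z|/\varepsilon+|t||\tau|\le4q(1+|z|). \]
Divide $|\sigma|$ by $q$ and expand the remainder in base $\beta$. This gives the stated cost.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition \ref{odd}, it is enough to prove (1). After increasing $n$ by one, we may assume that $\rk K<n$ and $\delta(K)\ge\delta_0$.

Put $K_0=K$. Successively choose a shortest nonzero vector $b_i\in K_{i-1}^*$, and put $K_i=K_{i-1}\cap b_i^\perp$. Stop at the first $p\ge0$ for which $K_p=0$ or $\lambda_1(K_p^*)\ge n^{-12}$. Proposition \ref{main} gives a frame of cost $n$ for $K_p$. If $K_p=0$, we use a single zero vector.

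For $1\le i\le p$, put $\eta_i=\max_{h\le i}|b_h|$, so that $\eta_i<n^{-12}$. The $b_i$ are Gram--Schmidt vectors of a Korkin--Zolotarev basis of $K^*$. Hence $|b_h|^2\le n^{1+\log n}|b_i|^2$ for $h\le i$, by \cite[Proposition 4.1]{LLS}. In particular $|b_i|\ge\eta_i^{\log n}$.

Apply Proposition \ref{extend} to $K_{i-1}$ and $b_i$ for $i=p,p-1,\dots,1$, with $\beta_i=\lceil\eta_i^{-1/4}\rceil$. At each step $k\le5\log n$, and the $\beta_i$ do not decrease along the process. So before step $i$ we have $m\le n^2$ and $R\le n^2\beta_i$. The hypothesis of the proposition holds, because
\[ 6R^2\sqrt m\,|b_i|\le24n^5\eta_i^{1/2}\le24/n. \]
We end with a frame for $K$, having added $O(n\log n)$ vectors.
\end{proof}

Since $\delta(K)\ge\mu(K)/n$, this proves the upper bounds in Theorem \ref{thm1}.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\sum_{a=1}^rz_az_a^\top$ be a shortest representation of a form in $n$ variables. Put $T=\lceil Cn(\log n)^{11}\rceil$, with $C$ as in Theorem \ref{thm2}, and suppose that $r\ge Tn$. For a set $S$ of indices, let $\rk S$ be the rank of $(z_a)_{a\in S}$. Choose a minimal nonempty $S$ with $|S|\ge T\rk S$. Then
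\[ |S\setminus S'|\ge T(\rk S-\rk S')\qquad\text{for all }S'\subseteq S. \]
By Edmonds' theorem \cite{Ed}, this condition implies that $(z_a)_{a\in S}$ contains $T$ disjoint bases of its span.

Let $K_S$ be the dual of the lattice generated by these vectors, equipped with the form $\sum_{a\in S}z_az_a^\top$. On any sublattice of $K_S$, each of the $T$ bases contributes a positive definite integral Gram matrix. The function $\det^{1/k}$ is superadditive on positive semidefinite $k\times k$ matrices, so $\delta(K_S)\ge T$. Theorem \ref{thm2}(1) now replaces the terms in $S$ by fewer than $T\le|S|$ squares, a contradiction. Thus $g_\z(n)<Tn$.

For $g_\Delta(n)$, apply the same argument to a shortest representation in which every $\langle w,z_a\rangle$ is odd. The functional $\langle w,\cdot\rangle$ defines an odd multiple of a primitive vector $w'\in K_S$. Every $\langle w',z_a\rangle$ with $a\in S$ is odd, so $w'$ is characteristic, and Theorem \ref{thm2}(2) applies.
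\end{proof}

\section{Lower bounds for $\mu_\z(n)$ and $\mu_\Delta(n)$}\label{lower}

\begin{prop}\label{count}
There is an integral lattice $K$ of rank $n$ with
\[ B(K,K)\subseteq2\z,\qquad\mu(K)\gg n^2\log n,\qquad\delta(K)\gg n\log n, \]
that is not represented by any $I_r$.
\end{prop}
\begin{proof}
By the Conway--Thompson theorem \cite[Chapter II, Theorem 9.5]{MH}, there is a lattice $L=L^*\subset\R^n$ with $\lambda_1(L)^2\ge c_1n$, where $c_1>0$ is absolute. Put $D=\lfloor\frac{c_1}{60}n\log n\rfloor$, and consider the forms
\[ X=2(DI+R),\qquad R\in S(L),\quad\|R\|\le D/2. \]
Their Gram matrices have even entries, and $DI\preceq X\preceq3DI$. Since $L$ is integral, each of them has $\mu\ge c_1nD$ and $\delta\ge D$. We show that almost none of them is a sum of squares.

Let $d=n(n+1)/2$, and use the entries on and above the diagonal as coordinates on symmetric matrices. Since $\vol L=1$, the lattice $S(L)$ has covolume $1$. By the net argument in Lemma \ref{round}, there is an absolute constant $c_2$ such that at least half of the cube $[-1,1]^d$ has operator norm at most $c_2\sqrt n$. Hence the ball $\|R\|\le D/4$ has volume at least $(D/(4c_2\sqrt n))^d$. Some translate of this ball contains at least that many points of $S(L)$. Subtracting one of these points from all of them, we find that our family has at least
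\[ \Big(\frac D{4c_2\sqrt n}\Big)^d\ge\exp\big(\tfrac15n^2\log n\big) \]
members.

On the other hand, at most $(2k+3)^n$ vectors of $L$ are shorter than $(k+1)\lambda_1(L)$. With $\alpha=3/c_1$, this gives
\[ \sum_{z\in L\setminus\{0\}}e^{-\alpha|z|^2}\le\sum_{k\ge1}(2k+3)^ne^{-3nk^2}\le\frac12. \]
So the sum of $\exp(-\alpha\sum_a|z_a|^2)$ over all finite sequences of nonzero vectors of $L$ is at most $2$. If a member of the family equals $\sum z_az_a^\top$, taking traces gives $\sum|z_a|^2\le3Dn$. Therefore at most
\[ 2e^{3\alpha Dn}\le2\exp\big(\tfrac3{20}n^2\log n\big) \]
members are sums of squares. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The upper bounds were proved in Section \ref{upper}, and Proposition \ref{count} gives the lower bound for $\mu_\z(n)$. Every primitive vector $w$ of the lattice $K$ in that proposition is characteristic. The coset $K+\frac12w$ is not represented by any $\Sigma_r$, because $K$ is not represented by any $I_r$. This gives the lower bound for $\mu_\Delta(n)$.
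\end{proof}

\begin{rmk}
We have not determined the power of $\log n$ in Theorem \ref{thm1}. Of the eleven logarithms in the upper bound, eight come from the use of the reverse Minkowski theorem in Lemma \ref{inverse}, two from the number of rows in Lemma \ref{kernel}, and one from the length of the cycle in Lemma \ref{cycle}.
\end{rmk}

\end{document}
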